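\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{\it Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\EB{{\bf E}}
\def\PB{{\bf P}}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\qed{\hfill\rule{6pt}{6pt}\medskip}
\begin{document}
\title{The upper critical dimension of the\\ Hwa--Kardar equation is four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hwa--Kardar equation is a Burgers equation on $\R^d$ whose flux points in
one direction and whose additive noise does not conserve mass. For $d\ge5$ and
every value of the coupling constant, its solution is shown to agree on large
scales with that of a linear heat equation driven by the same noise. The error
is polynomially small, uniformly in time. For $d\le4$ no such approximation
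exists. The proof needs neither an invariant measure nor a perturbation
expansion.
\end{abstract}

\noindent{\large KEY WORDS}\hspace{0.4cm}
stochastic Burgers equation, self-organized criticality, Edwards--Wilkinson
limit, diffusion in random environment

\vspace{10pt}
\noindent{\it Mathematics Subject Classification (2020)}:
Primary 60H15; Secondary 60K37, 82C27

\section{Motivation and Summary}

The subject of this paper is the equation
\begin{equation}\label{HK}
\partial_t u\,=\,\Delta u-\frac{\lambda}{2}\,\partial_1(u^2)+\phi*\xi,
\qquad u(0,\cdot)=0,
\end{equation}
on $\R^d$. Here $\lambda\ne0$ is the coupling constant, $\partial_1$ is the
derivative in the first coordinate, $\xi$ is space-time white noise and $\phi$
is a spatial mollifier. Hwa and Kardar \cite{HK89,HK92} proposed (\ref{HK}) as a
continuum model of a sandpile on a slope which is fed at random. It also
describes an interface in a shear flow \cite{BCT}.

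The rescaled field $R^{d/2-1}u(R^2t,Rx)$ solves an equation of the same form
with coupling constant $\lambda R^{2-d/2}$. This is the basis of the prediction
that the upper critical dimension is four: above it the large scales should be
governed by a linear equation, and otherwise they should not.

Power counting only says that a small coupling becomes smaller, and it cannot
exclude a second phase at large $\lambda$. The KPZ equation shows that this
danger is real. Its non-linearity is irrelevant for $d\ge3$, and Gaussian limits
are known for weak noise \cite{MU,DGRZ,CNN}, but strong noise produces strong
disorder \cite{MSZ}. For Burgers equations with {\it conservative} noise there
are Gaussian limit theorems at arbitrary coupling, see \cite{CGT} for $d\ge3$ and
\cite{CMT,CKM} for $d=2$. They rest on the invariance of a Gaussian measure. The
stationary solutions constructed in \cite{DGR,D} also need a forcing in gradient
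form. For (\ref{HK}) with $d\ge2$, no explicit invariant measure and no
Cole--Hopf transform is known, and I have found no rigorous result on its large
scales in the literature.

This paper proves the prediction for every $\lambda\ne0$. Write $x=(x_1,x')$, let
$\Delta'$ be the Laplacian in $x'$, and let $U_\nu$ solve
\begin{equation}\label{EW}
\partial_tU_\nu\,=\,A_\nu U_\nu+\phi*\xi,\qquad U_\nu(0,\cdot)=0,
\qquad A_\nu=\nu\,\partial_1^2+\Delta'.
\end{equation}
For a test function $\psi$ put $\psi_R=\psi(\cdot/R)$. The typical size of
$\langle U_\nu(t),\psi_R\rangle$ for $t\ge R^2$ is $R^{d/2+1}$. It will be shown
that, if $d\ge5$, there are $\nu\in[1,\infty)$ and $\kappa>0$ such that
\begin{equation}\label{main}
\sup_{t\ge0}\,\big(\E\,\langle u(t)-U_\nu(t),\psi_R\rangle^2\big)^{1/2}
\,\le\,C_\psi\,R^{d/2+1-\kappa},\qquad R\ge1.
\end{equation}
If $d\le4$ then, whatever the value of $\nu$, the difference is not even
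$o(R^{d/2+1})$ in probability.

The response of $u$ to the noise is the transition kernel of a diffusion with
drift $u\,e_1$, so (\ref{main}) amounts to homogenization of this diffusion. The
drift is neither small nor divergence free, and its law is unknown. What helps is
that the transverse coordinates of the diffusion form a Brownian motion which
does not feel the noise. For this reason the primitive of $u$ in $x_1$ satisfies
a strong concentration inequality. The primitive depends concavely on its initial
value, and Galilean invariance says exactly how concave it is on average. The
concentration therefore passes to the transition kernel
(Lemma \ref{conc}), which is enough to run a central limit argument over scales
(Proposition \ref{clt}).

Several ingredients are borrowed. Galilean invariance is combined with convexity
in the study of the one-dimensional forced Burgers equation \cite{BCK,BL}.
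Bounding the wandering of paths by the concentration of an energy goes back to
\cite{NP}, and \cite{DEHP} does so in a shear invariant Gaussian environment.
Comparing quenched and annealed kernels scale by scale is the strategy of
\cite{BK}, where the disorder is small. The argument for $d\le4$ is a
Cameron--Martin shift in the spirit of Mermin and Wagner.

The true large scale behaviour for $d\le4$, in particular the logarithmic
corrections expected for $d=4$, is not determined here.

\section{Notation and Results}

Let $\phi\in C_c^\infty(\R^d)$ be non-negative and even in $x_1$, with
$m=\int\phi>0$, and put $W(t)=\int_0^t\phi*\xi(r)\,\dd r$. Multiplying $u$ by
$\lambda$, and changing the sign of $\xi$ if $\lambda<0$, replaces $\phi$ by
$|\lambda|\phi$ and $\lambda$ by $1$. As $m$ is arbitrary, \underline{$\lambda=1$
is assumed from now on}. Put $n=d-1$ and let $q_t$ be the kernel of
$e^{t\Delta'}$ on $\R^n$. Constants $C$ may depend on $d$, $\phi$, the test
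function $\psi$ and exponents such as $p$ and $\eps$, but not on times, points
or scales.

A function of $(t,x)$ is called {\it tame} if it and all its spatial derivatives
are continuous and $O((1+|x|)^a)$ for every $a>0$, locally uniformly in $t$. By
Lemma \ref{basic} in the Appendix, the equation
\begin{equation}\label{forced}
\dd v\,=\,(\Delta v-v\,\partial_1v)\,\dd t+\dd w
\end{equation}
has a unique tame solution for every forcing $w$ and every initial value used
below. It is monotone in the initial value and in $\dd w$. The solution for $w=W$
and $v(0)=0$ is $u$.

The law of $u$ is invariant under spatial translations and under
$u(t,x_1,x')\mapsto-u(t,-x_1,x')$. In particular $\E u=0$. There is also the
{\it Galilean symmetry}. Let $c$ be a smooth function on $[s,\infty)$ with
$c(s)=0$. If $v$ solves (\ref{forced}) on $[s,\infty)$ with forcing $w+\dot c$,
then
\begin{equation}\label{galilei}
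\tilde v(t,x)\,=\,v(t,x+c(t)e_1)-\dot c(t)
\end{equation}
solves it with the forcing given by $\dd\tilde w(t,x)=\dd w(t,x+c(t)e_1)$. If
$w=W$, and $\tilde w=w$ before time $s$, then $\tilde w$ has the law of $W$,
because the noise is white in time.

Let $B$ be a $d$-dimensional Brownian motion independent of $\xi$. Expectation
over $B$ is denoted by $\EB$, expectation over $\xi$ by $\E$, and $\|\cdot\|_p$
is the $L^p$-norm with respect to both. The {\it backward path} from $(t,x)$ is
$$Z_r\,=\,x-e_1\int_r^tu(\sigma,Z_\sigma)\,\dd\sigma+\sqrt2\,B_{t-r},
\qquad 0\le r\le t.$$
Write $Z_r=(\zeta_r,\beta_r)\in\R\times\R^n$. The transverse part $\beta$ is
independent of $\xi$. For fixed $B$ and $x'$, the coordinate $\zeta_r$ is
increasing in $x_1$ and decreasing in the field $u$. The function
$P_{s,t}f(x)=\EB f(Z_s)$ solves
$$\partial_tP_{s,t}f\,=\,\Delta P_{s,t}f-u\,\partial_1P_{s,t}f,\qquad P_{s,s}f=f.$$
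Let $\mu_{s,t}$ be the law of $Z_s-x$ under $\E\EB$ and let $\varphi_{s,t}$ be its
characteristic function. This law does not depend on $x$ and is symmetric in the
first coordinate.

The {\it forward path} from $(s,y)$ solves
$\dd X_r=u(r,X_r)e_1\,\dd r+\sqrt2\,\dd B_r$. Put
$\Pi_{s,t}\psi(y)=\EB\psi(X_t)$. Since $\partial_1P_{s,t}f$ solves the
Fokker--Planck equation of $X$,
\begin{equation}\label{dual}
\langle\Pi_{s,t}\psi,\partial_1f\rangle\,=\,\langle\psi,\partial_1P_{s,t}f\rangle
\end{equation}
for $\psi\in C_c^\infty$. By monotone convergence this extends to bounded
$\psi\ge0$ if $\partial_1f\ge0$ is integrable. Taking expectations gives
\begin{equation}\label{annealed}
\E\,\Pi_{s,t}\psi(y)\,=\int\psi(y-z)\,\mu_{s,t}(\dd z),
\end{equation}
so $y-X_t$ also has law $\mu_{s,t}$.

Given a scale $T\ge1$, the notation $Y\prec A$ means that
$\|Y\|_p\le C_{p,\eps}T^\eps A$ for all $p<\infty$ and $\eps>0$, uniformly in $T$
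and in all other parameters. Let $\mathscr L$ be the set of functions
$f(x)=ax_1+f_0(x)$ such that $|\partial_1f|\le1$ and $f_0$ is smooth and bounded
together with all its derivatives.

The main theorem rests on two results, both proved in Section \ref{proofs}. In
the first one, the point is that $4/9<1/2$.

\begin{lemma}\label{conc}
Let $d\ge5$. For $f\in\mathscr L$, $0\le t-s\le T$, $j\in\R$ and $x'\in\R^n$,
$$\sup_{z\in[j,j+1]}\big|P_{s,t}f(z,x')-\E P_{s,t}f(z,x')\big|\,\prec\,T^{4/9}.$$
\end{lemma}

\begin{prop}\label{clt}
Let $d\ge5$.
\begin{itemize}
\item[(i)] If $0\le t-s\le T$ then $\zeta_s-x_1\prec T^{1/2}$.
\item[(ii)] There is $\nu\in[0,\infty)$ such that, for all $s\ge0$, $T\ge1$ and
$k\in\R^d$,
$$\big|\varphi_{s,s+T}(k)-e^{-T(\nu k_1^2+|k'|^2)}\big|
\,\le\,C\,(1+|k|\sqrt T)^4\,T^{-1/100}.$$
\item[(iii)] This constant satisfies $\nu\ge1$.
\end{itemize}
\end{prop}

To deduce (\ref{main}), fix $\psi\in C_c^\infty(\R^d)$ and $t$, and put
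$$g_r=\Pi_{r,t}\psi_R,\qquad\bar g_r=e^{(t-r)A_\nu}\psi_R,\qquad
a=\frac1{40d},\qquad b=\frac a{d+2}.$$
By Lemma \ref{basic}(iii) and (\ref{dual}), the derivative of
$\langle u(t)-U_\nu(t),\psi_R\rangle$ when $\xi$ is shifted in direction $h$ is
$\int_0^t\langle g_r-\bar g_r,\phi*h(r)\rangle\,\dd r$. The Gaussian Poincar\'e
inequality (Lemma \ref{poincare}) gives
\begin{equation}\label{reduce}
\E\,\langle u(t)-U_\nu(t),\psi_R\rangle^2
\,\le\,C\int_0^t\E\|g_r-\bar g_r\|_{L^2}^2\,\dd r.
\end{equation}
Write $T=t-r$. The transverse part of $X$ is Brownian and $n\ge4$, so
$$|g_r|+|\bar g_r|\,\le\,C\min\{1,(R^2/T)^2\}.$$
Moreover $\E\|g_r\|_{L^1}+\|\bar g_r\|_{L^1}\le CR^d$ by (\ref{annealed}). Hence
the times with $T\le R^{2-b}$ or $T\ge R^{2+b}$ contribute at most $CR^{d+2-b}$
to (\ref{reduce}). The same bounds prove (\ref{main}) for bounded $R$, so $R$ may
be assumed large. For the remaining times it will be shown that
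\begin{equation}\label{pointwise}
\sup_y\,\E|g_r(y)-\bar g_r(y)|\,\le\,CR^{-a},
\qquad R^{2-b}\le T\le R^{2+b}.
\end{equation}
This is enough. Indeed, by (\ref{annealed}) and Proposition \ref{clt}(i), the
integral of $\E|g_r|+|\bar g_r|$ over $\{|y|>R^{1+b}\}$ is bounded. So these
times contribute at most $CR^{2+b}R^{d(1+b)}R^{-a}=CR^{d+2-b}$, and (\ref{main})
follows with $\kappa=b/2$.

Consider first the mean in (\ref{pointwise}). By (\ref{annealed}), Fourier
inversion and Proposition \ref{clt}(ii),
$$|\E g_r(y)-\bar g_r(y)|\,\le\,C(1+\sqrt T/R)^4\,T^{-1/100}\,\le\,CR^{-a}.$$
It remains to bound $\E|g_r(y)-\E g_r(y)|$. The function $\psi$ is the difference
of the primitives in $x_1$ of the positive and negative parts of
$\partial_1\psi$. So for this purpose one may assume that $\psi$ is such a
primitive. Then $\psi$ is bounded and non-decreasing in $x_1$, and
$\partial_1\psi$ is bounded with compact support. Every $g_\sigma$ is now
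non-decreasing in $y_1$.

Put $\tau=R^{2-4a}\le T$ and $\ell=R^{1-a}$. Choose a smooth probability density
$\eta$ supported in $[1,2]$, and define
$$\rho_+(z)=\ell^{-1}\eta\big((z_1-y_1)/\ell\big)\,q_\tau(z'-y'),
\qquad\rho_-(z)=\rho_+(z+3\ell e_1).$$
Since $g_r(y)=\EB g_{r+\tau}(X_{r+\tau})$, monotonicity gives
\begin{equation}\label{sandwich}
\langle\rho_-,g_{r+\tau}\rangle-{\cal E}\,\le\,g_r(y)\,\le\,
\langle\rho_+,g_{r+\tau}\rangle+{\cal E},
\end{equation}
where ${\cal E}=C\,\PB(|X_{r+\tau}\cdot e_1-y_1|>\ell)$. As
$\ell/\sqrt\tau=R^a$, Proposition \ref{clt}(i) yields $\E{\cal E}\le C/R$. By
(\ref{annealed}), the means of the two pairings in (\ref{sandwich}) differ by at
most $3\ell\|\partial_1\psi_R\|_{L^\infty}\le CR^{-a}$.

To bound their fluctuations, let $f(z)=\int_{-\infty}^{z_1}\rho_\pm(\cdot,z')$. By
(\ref{dual}) and Fubini's theorem,
$$\langle\rho_\pm,g_{r+\tau}\rangle\,=\int\partial_1\psi_R(x)\,
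\big[P_{r+\tau,t}f(+\infty,x')-P_{r+\tau,t}f(x)\big]\,\dd x.$$
The term $P_{r+\tau,t}f(+\infty,x')=q_T(x'-y')$ is deterministic. Also
$\|\partial_1\psi_R\|_{L^1}=CR^n$ and $|\partial_1f|\le C\ell^{-1}\tau^{-n/2}$. By
Lemma \ref{conc}, each pairing differs from its mean in $L^1$ by at most
$$CR^n\,\ell^{-1}\tau^{-n/2}\,R^{4(2+b)/9+\eps}
\,\le\,CR^{-1/9+2ad+\eps}\,\le\,CR^{-a}$$
for small $\eps$. This proves (\ref{pointwise}), and hence (\ref{main}).

\medskip
Now let $d\le4$. Suppose that, for some $\nu\ge0$ and along some sequence
$R\to\infty$,
\begin{equation}\label{suppose}
R^{-d/2-1}\langle u(R^2)-U_\nu(R^2),\psi_R\rangle\to0
\quad\mbox{in probability, for all }\psi\in C_c^\infty(\R^d).
\end{equation}
For a bounded function $h$ with compact support in $[0,1]\times\R^d$ put
$$h_R(t,x)=R^{-d/2-1}h(t/R^2,x/R),\qquad
L(h,\psi)=m\int_0^1\langle h(t),e^{(1-t)A_\nu}\psi\rangle\,\dd t.$$
The $L^2$-norm of $h_R$ does not depend on $R$. By the Cameron--Martin theorem,
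(\ref{suppose}) remains true when $\xi$ is shifted by functions of bounded
$L^2$-norm. So, with the noise $\xi+h_R$, the variable
$R^{-d/2-1}\langle u(R^2),\psi_R\rangle$ converges in law to a Gaussian with mean
$L(h,\psi)$. Its variance does not depend on $h$ and is unchanged by translating
$\psi$.

Fix $\psi\ge0$, $\psi\ne0$, and $\alpha,N>0$, and take $h(t,x)=\psi(x)$. Compare
two solutions, both started from zero:
\begin{itemize}
\item $v_1$ is driven by $\xi+h_R+\alpha m^{-1}R^{-3}{\bf1}_{\{|x|\le NR\}}$;
\item $v_2$ is driven by $\xi+h_R+\alpha m^{-1}R^{-3}$.
\end{itemize}
Then $v_1\le v_2$. On $[0,R^2]$, the last term in the noise of $v_1$ is
$R^{d/2-2}$ times a shift of the form just considered. Let
$\gamma=\lim R^{d/2-2}$, which is $0$ or $1$ because $d\le4$. The limit law for
$v_1$ is Gaussian with mean
$$L(h,\psi)+\gamma\alpha\int_0^1
\langle{\bf1}_{\{|x|\le N\}},e^{(1-t)A_\nu}\psi\rangle\,\dd t.$$
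To $v_2$ apply (\ref{galilei}) with $c(t)=\alpha R^{-3}t^2/2$. The transformed
solution is driven by a white noise shifted by $h^\alpha_R$, where
$h^\alpha(t,x)=h(t,x+\alpha t^2e_1/2)$. So the limit law for $v_2$ is Gaussian
with the same variance and with mean
$$L\big(h^\alpha,\psi(\cdot+\alpha e_1/2)\big)+\gamma\alpha\int\psi.$$
The two means must be ordered. Letting $N\to\infty$ gives
$$\int_0^1\langle\psi,e^{(1-t)A_\nu}\psi\rangle\,\dd t\,\le
\int_0^1\big\langle\psi,(e^{(1-t)A_\nu}\psi)
(\cdot+\alpha(1-t^2)e_1/2)\big\rangle\,\dd t.$$
The left side is positive and the right side tends to zero as $\alpha\to\infty$.
So (\ref{suppose}) is impossible, and the following theorem is proved.

\begin{theo}\label{thm}
Let $u$ solve (\ref{HK}) with any $\lambda\ne0$.
\begin{itemize}
\item[(i)] If $d\ge5$, there is $\nu\in[1,\infty)$, depending on $d,\lambda,\phi$,
such that (\ref{main}) holds for all $\psi\in C_c^\infty(\R^d)$ with
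$\kappa=1/(80d(d+2))$.
\item[(ii)] If $d\le4$, there is no $\nu\in[0,\infty)$ and no sequence
$R\to\infty$ for which (\ref{suppose}) holds.
\end{itemize}
\end{theo}

\begin{rem}\rm
\begin{itemize}
\item[(i)] For $d\ge5$ it follows that $R^{d/2-1}u(R^2t,Rx)$, tested against
finitely many test functions at finitely many times, converges in law to the
solution of the Edwards--Wilkinson equation $\partial_tU=A_\nu U+m\xi$, $U(0)=0$.
The bound (\ref{main}) is uniform in time. Hence, if $t_R/R^2\to\infty$, then
$R^{d/2-1}u(t_R,Rx)$ converges in the same sense to the Gaussian free field with
covariance $\frac{m^2}2(-A_\nu)^{-1}$.
\item[(ii)] The decisive use of $d\ge5$ is the convergence of
$\int_1^\infty\sigma^{-n/2}\sqrt\sigma\,\dd\sigma$ in the proof of
Lemma \ref{averaged}. No attempt was made to optimize $\kappa$. The inequality
$\nu\ge1$ should be strict, but this is not proved here.
\end{itemize}
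\end{rem}

\section{Proofs}\label{proofs}

Throughout this section $d\ge5$. Some preparation is needed before
Lemma \ref{conc} and Proposition \ref{clt} can be proved.

Fix $s\le t$. Let $f$ be smooth, with all derivatives of polynomial growth and
$\partial_1f$ tame. Let $u^f$ be the solution which equals $u$ before time $s$ and
is restarted at time $s$ from $u(s)+\partial_1f$. Its backward path, built from
the same $B$, is $Z^f=(\zeta^f,\beta)$. Let $G^f$ solve
$$\partial_tG^f\,=\,\Delta G^f-\tfrac12(u+u^f)\,\partial_1G^f,\qquad G^f(s)=f.$$
Both $\partial_1G^f$ and $u^f-u$ solve the linear equation obtained by
differentiating in $x_1$, so they are equal. Therefore
\begin{eqnarray*}
(\partial_t-\Delta)G^f&=&-\tfrac12\big((u^f)^2-u^2\big)\\
&=&-u\,\partial_1G^f-\tfrac12(u^f-u)^2
\;=\;-u^f\partial_1G^f+\tfrac12(u^f-u)^2.
\end{eqnarray*}
The Feynman--Kac formula turns the last two expressions into
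\begin{equation}\label{concave}
P_{s,t}f(x)-G^f(t,x)\,=\,\frac12\int_s^t\EB(u^f-u)^2(r,Z_r)\,\dd r,
\qquad G^f(t,x)\,\ge\,\EB f(Z^f_s).
\end{equation}

For $f=\theta x_1$ write $u^\theta,\zeta^\theta,G^\theta$. Also put
$\chi_{r,t}(x)=\EB\zeta_r-x_1$, a centred stationary field. Apply (\ref{galilei})
with $c(r)=\theta(r-s)$. It shows that, after time $s$, the variable
$u^\theta(r,x)$ has the law of $u(r,x)+\theta$. It also shows that, for all
$0\le r\le t$,
\begin{equation}\label{shift}
\zeta^\theta_r-x_1+\theta\min\{t-r,t-s\}\quad\mbox{and}\quad\zeta_r-x_1
\end{equation}
have the same law, and so do their expectations under $\EB$. In particular
$\E((u^\theta)^2-u^2)=\theta^2$ after time $s$, and Duhamel's formula gives
\begin{equation}\label{mean}
\E G^\theta(t,x)\,=\,\theta x_1-\theta^2(t-s)/2.
\end{equation}

The next step is a variance bound. Suppose that the derivative of a random
variable $F$, when $\xi$ is shifted in direction $h$, is
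\begin{equation}\label{form}
\int_0^t\EB\int_{I_r}(\phi*h)(r,z,\beta_r)\,\dd z\,\dd r.
\end{equation}
Here $I_r$ is a random oriented interval and, under $\EB$, the variable $\beta_r$
has a translate of $q_{\tau+t-r}$ as its density, for some $\tau\ge0$. Since
$(\phi*h)^2\le m\,\phi*h^2$ and $n\ge4$,
$$\EB\int_\R(\phi*h)^2(r,z,\beta_r)\,\dd z
\,\le\,C(1+\tau+t-r)^{-2}\,\|h(r)\|_{L^2}^2.$$
The Cauchy--Schwarz inequality, first in $(B,z)$ and then in $r$, followed by
Lemma \ref{poincare}, gives for $p\ge2$
\begin{equation}\label{key}
\|F-\E F\|_p^2\,\le\,C\int_0^t(1+\tau+t-r)^{-2}\,\big\|\EB|I_r|\big\|_p\,\dd r.
\end{equation}
By Lemma \ref{basic}(iii), two kinds of variables have a derivative of the form
(\ref{form}) with $\tau=0$.
\begin{itemize}
\item For $F=\int_y^{y+\ell}u(t,z,x')\,\dd z$, the interval $I_r$ joins the
backward paths from $(t,y,x')$ and $(t,y+\ell,x')$.
\item For $F=G^f(t,x)$ with deterministic $f$, it runs from $\zeta_r$ to
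$\zeta^f_r$. To see this, let $H_\eps$ and $H^f_\eps$ be the functions of
Lemma \ref{basic}(iii) for $u$ and $u^f$. The change of $G^f$ under the shift
equals $H^f_\eps-H_\eps$, because both vanish at time $s$ and solve the heat
equation with the same source.
\end{itemize}
Let $Q_\tau=e^{\tau\Delta'}$. Including a Gaussian starting point $x'$ in $\EB$
shows that (\ref{key}) applies to $Q_\tau G^f(t,x)$ for any $\tau\ge0$.

\begin{lemma}\label{averaged}
Let $p\ge2$. Then $\|\chi_{s,t}(x)\|_p\le C\sqrt{t-s}$ for all $s\le t$. Moreover,
for $f\in\mathscr L$, $0\le t-s\le T$, $\tau\ge0$ and $\theta>0$,
$$\big\|Q_\tau(P_{s,t}f-\E P_{s,t}f)(x)\big\|_p\,\le\,2\theta T
+\frac C\theta\Big(\theta\log(1+T)+(1+\tau)^{-1/2}\Big)^{1/2}.$$
\end{lemma}
{\it Proof.} Fix a horizon $t_0$ and put
$$M\,=\sup_{0\le r<t\le t_0}\|\chi_{r,t}(0)\|_p\big/\sqrt{t-r}.$$
This is finite by Lemma \ref{basic}(iv). Let $t\le t_0$, and allow any $T>0$. By
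comparison, $u$ and $u^{\theta f}$ lie between $u^{-\theta}$ and $u^\theta$. So
$\zeta_r$ and $\zeta_r^{\theta f}$ lie between $\zeta^\theta_r$ and
$\zeta_r^{-\theta}$, and (\ref{shift}) gives
$$\big\|\EB|\zeta^{\theta f}_r-\zeta_r|\big\|_p
\,\le\,\big\|\EB(\zeta^{-\theta}_r-\zeta^\theta_r)\big\|_p
\,\le\,2\theta\min\{t-r,T\}+2M\sqrt{t-r}.$$
Since $\int_0^\infty(1+\sigma)^{-2}\min\{\sigma,T\}\,\dd\sigma=\log(1+T)$,
inequality (\ref{key}) yields
\begin{equation}\label{Gconc}
\big\|Q_\tau(G^{\theta f}-\E G^{\theta f})(t,x)\big\|_p^2
\,\le\,C\Big(\theta\log(1+T)+M(1+\tau)^{-1/2}\Big).
\end{equation}
The same bound holds for $G^\theta$ and $G^{-\theta}$.

By comparison again,
$(u^{\theta f}-u)^2\le(u^\theta-u)^2+(u^{-\theta}-u)^2$. Apply the identity in
(\ref{concave}) to $\theta f$ and to $\pm\theta x_1$. The linear terms cancel,
leaving
$$0\,\le\,\theta P_{s,t}f-G^{\theta f}(t)\,\le\,-G^\theta(t)-G^{-\theta}(t).$$
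By (\ref{mean}), the right side has mean at most $\theta^2T$. Together with
(\ref{Gconc}) this gives
\begin{equation}\label{withM}
\big\|Q_\tau(P_{s,t}f-\E P_{s,t}f)(x)\big\|_p\,\le\,2\theta T
+\frac C\theta\Big(\theta\log(1+T)+M(1+\tau)^{-1/2}\Big)^{1/2}.
\end{equation}
Take $f=x_1$, $\tau=0$, $T=t-s$ and $\theta=T^{-1/2}$. As $\log(1+T)\le\sqrt T$,
it follows that $M\le2+C\sqrt{1+M}$. Thus $M$ is bounded independently of $t_0$,
which proves both claims.\qed

\begin{lemma}\label{moments}
For every $p<\infty$ and all $t,\ell\ge0$,
$$\|u(t,x)\|_p\le C,\qquad
\Big\|\int_y^{y+\ell}u(t,z,x')\,\dd z\Big\|_p\le C\sqrt{1+\ell}.$$
If $0\le t-s\le T$ then $\sup_{r\in[s,t]}|\zeta_r-x_1|\prec T$.
\end{lemma}
{\it Proof.} For the line integral,
$\EB|I_r|=\ell+\chi_{r,t}(y+\ell,x')-\chi_{r,t}(y,x')$. So the second bound follows
from (\ref{key}) and Lemma \ref{averaged}.

Let $p$ be an even integer and $S(t)=\sup_{z\in[0,1]}|u(t,z,0)|$. The function
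$u(t,\cdot,0)$ attains its average over $[0,1]$ somewhere. Integrating the
derivative of $|u|^{p/2}$ from that point gives
$$\E S^p\,\le\,C+\tfrac{p^2}2\,\E\big[u^{p-2}|\nabla u|^2\big].$$
By It\^o's formula and translation invariance,
$$\frac{\dd}{\dd t}\E u^p\,=\,-p(p-1)\,\E\big[u^{p-2}|\nabla u|^2\big]
+\tfrac{p(p-1)}2\|\phi\|_{L^2}^2\,\E u^{p-2}\,\le\,C-\tfrac12\E S^p.$$
Since $\E u^p\le\E S^p$, this gives $\sup_t\E u^p\le C$, and then
$\int_s^t\E S(r)^p\,\dd r\le CT$ for $t-s\le T$ and $T\ge1$.

Fix $\eps\in(0,1/2)$ and put
$\Lambda_r=\sup_z(1+|z-x_1|)^{-\eps}|u(r,z,\beta_r)|$. As $\beta$ is independent
of $u$, summing over unit intervals gives $\|\Lambda_r\|_p^p\le C\,\E S(r)^p$ when
$p\eps>1$. Hence $\|\int_s^t\Lambda_r\,\dd r\|_p\le CT$. The supremum $Y$ in the
lemma satisfies
$$Y\,\le\,(1+Y)^\eps\int_s^t\Lambda_r\,\dd r+\sqrt2\sup_{\sigma\le T}|B_\sigma|.$$
Thus all its moments are bounded by $CT^{1/(1-\eps)}$ in norm.\qed

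The following observation allows random fields to be evaluated along the path.

\begin{lemma}\label{sample}
Let $V$ be a random field with $\sup_{z\in[j,j+1]}|V(z,y')|\prec A$, uniformly in
$j$ and $y'$. Let $(\zeta,\beta)$ be a random point such that $\beta$ is
independent of $V$ and $\zeta-x_1\prec T$. Then $V(\zeta,\beta)\prec A$.
\end{lemma}
{\it Proof.} One has $|V(\zeta,\beta)|\le(2+|\zeta-x_1|)^\eps\Lambda$, where
$$\Lambda\,=\,\sup_{j\in\mathbb Z}\,(1+|j|)^{-\eps}
\sup_{z\in[j,j+1]}|V(x_1+z,\beta)|.$$
For $p\eps>1$, summing $p$-th moments over $j$ gives $\|\Lambda\|_p\le CT^\eps A$.
Now use H\"older's inequality. No independence between $\zeta$ and $V$ is
needed.\qed

\noindent{\bf Proof of Lemma \ref{conc}.}
Writing $f=2\cdot\frac12(f+x_1)-x_1$, one may assume that
$0\le\partial_1f\le1$. Then $P_{s,t}f$ is non-decreasing in $x_1$. Its mean is an
average of translates of $f$, hence $1$-Lipschitz in $x_1$. So it suffices to
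prove the bound at a single point $x$.

Put $\tau=T^{4/9}$. If $t-s\le\tau$, then Lemma \ref{moments} gives
$P_{s,t}f(x)-\EB f(x_1,\beta_s)\prec\tau$. The subtracted term is deterministic,
so the claim follows.

Otherwise, fix $\delta\in(0,1/2)$, let $\ell=\tau T^\delta$, and put
$$v=P_{s,t-\tau}f,\qquad v_\pm=Q_\tau v(x_1\pm\ell,x').$$
Then $P_{s,t}f(x)=\EB v(\zeta_{t-\tau},\beta_{t-\tau})$ and
$v_\pm=\EB v(x_1\pm\ell,\beta_{t-\tau})$. Since $v$ is non-decreasing in $x_1$,
$$v_--{\cal E}\,\le\,P_{s,t}f(x)\,\le\,v_++{\cal E},$$
where
$${\cal E}\,=\,\sum_\pm\EB\Big[{\bf1}_{\{|\zeta_{t-\tau}-x_1|>\ell\}}\,
\big|v(\zeta_{t-\tau},\beta_{t-\tau})-v(x_1\pm\ell,\beta_{t-\tau})\big|\Big].$$
By Lemma \ref{moments}, the event in the indicator has probability at most
$C_NT^{-N}$ under $\E\EB$, for every $N$. The differences of $v$ are $\prec T$.
Indeed, they are averages of differences of $f$ at the ends of two backward paths
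with the same transverse part, and Lemma \ref{moments} applies to both paths.
Hence $\|{\cal E}\|_p\le C$.

Next, $0\le\E v_+-\E v_-\le2\ell$. Finally, Lemma \ref{averaged} with
$\theta=T^{-5/9}$ gives
$$\|v_\pm-\E v_\pm\|_p\,\le\,2T^{4/9}+CT^{5/18}\sqrt{\log(1+T)}+CT^{5/9-1/9}
\,\le\,CT^{4/9}.$$
So $P_{s,t}f(x)$ is within $CT^{4/9+\delta}$ of a constant in $L^p$. As $\delta$
is arbitrary, the lemma follows.\qed

\noindent{\bf Proof of Proposition \ref{clt}(i).}
Suppose that $\zeta_s-x_1\prec T^\alpha$ holds for all $T$ and all intervals of
length at most $T$, where $\alpha\ge1/2$. By Lemma \ref{moments} this is true for
$\alpha=1$. Divide $[s,t]$ by points $s=t_0\le\dots\le t_K=t$ into
$K=\lceil T^{1/9}\rceil$ equal blocks, each of length at most $T^{8/9}$. The
sequence
$$N_l\,=\,\zeta_{t_l}+\chi_{s,t_l}(Z_{t_l}),\qquad l=K,K-1,\dots,0,$$
is a martingale by the Markov property of $Z$. It starts at $x_1+\chi_{s,t}(x)$
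and ends at $\zeta_s$.

Lemma \ref{conc} with $f=x_1$ and Lemma \ref{sample} give
$\chi_{s,t_l}(Z_{t_l})\prec T^{4/9}$. Let $V(y)$ be the longitudinal displacement,
over $[t_l,t_{l+1}]$, of the backward path started at $(t_{l+1},y)$ and driven by
the increments of $B$ in that block. This field is independent of
$\beta_{t_{l+1}}$. Since $y_1+V(y)$ is increasing in $y_1$, the supremum of $|V|$
over a unit interval exceeds its values at the endpoints by at most $1$. So
Lemma \ref{sample} gives $\zeta_{t_l}-\zeta_{t_{l+1}}\prec T^{8\alpha/9}$.

All increments of $N$ are therefore $\prec T^{8\alpha/9}$, and Burkholder's
inequality yields $\zeta_s-x_1\prec T^{1/18+8\alpha/9}$. The iterates of
$\alpha\mapsto1/18+8\alpha/9$ converge to $1/2$, which proves (i).\qed

\noindent{\bf Proof of Proposition \ref{clt}(ii).}
Let $\Sigma(s,t)=\E\EB(\zeta_s-x_1)^2$. By (i) and the symmetry of $\mu_{s,t}$,
for $t-s\le T$,
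\begin{equation}\label{taylor}
\varphi_{s,t}(k)-1+\tfrac12\Sigma(s,t)k_1^2+(t-s)|k'|^2\,\prec\,|k|^3T^{3/2}.
\end{equation}
The aim is to show that $\Sigma(s,t)$ is close to a multiple of $t-s$. This takes
two steps, because $u$ is not stationary in time.

{\it Approximate additivity.} Let ${\rm e}_k(x)=e^{ik\cdot x}$, so that
$\E P_{s,t}{\rm e}_k=\varphi_{s,t}(k){\rm e}_k$. Let $s\le r\le t$ with
$t-s\le T$. Apply Lemma \ref{conc} to the real and imaginary parts of
${\rm e}_k/|k|$, and then Lemma \ref{sample}. This gives
$(P_{s,r}{\rm e}_k-\varphi_{s,r}(k){\rm e}_k)(Z_r)\prec|k|T^{4/9}$. Taking
expectations,
\begin{equation}\label{factor}
\varphi_{s,t}(k)-\varphi_{s,r}(k)\varphi_{r,t}(k)\,\prec\,|k|T^{4/9}.
\end{equation}
Insert (\ref{taylor}) with $k=T^{-19/36}e_1$ and divide by $|k|^2$. The result is
\begin{equation}\label{additive}
\Sigma(s,t)-\Sigma(s,r)-\Sigma(r,t)\,\prec\,T^{35/36}.
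\end{equation}

{\it Approximate stationarity.} Let $t=s+T$. The claim is that
\begin{equation}\label{age}
\Sigma(s,s+T)-\Sigma(0,T)\,\prec\,T^{71/72}.
\end{equation}
Take the random function $f(x)=-\int_0^{x_1}u(s,z,x')\,\dd z$. Then $\hat u=u^f$
is the solution restarted from zero at time $s$. Mark with a hat all objects built
from $\hat u$. On $[s,t]$, the field $\hat u$ has the law of $u$ on $[0,T]$. So all
previous estimates apply to it, and $\hat\Sigma(s,t)=\Sigma(0,T)$. The two parts
of (\ref{concave}) give
$${\cal H}\,:=\,\frac14\int_s^t\EB(\hat u-u)^2(r,Z_r)\,\dd r
\,\le\,\frac12\,\EB\int_{\zeta_s}^{\hat\zeta_s}u(s,z,\beta_s)\,\dd z.$$
By Lemma \ref{moments}, the field
$V(y)=(1+|y_1-x_1|)^{-1/2}\int_{x_1}^{y_1}u(s,z,y')\,\dd z$ satisfies the
hypothesis of Lemma \ref{sample} with $A=1$. Together with (i) this yields
$\E{\cal H}\prec T^{1/4}$.

Choose a power $K$ of two with $\sqrt T/2<K\le\sqrt T$, and divide $[s,t]$ into
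$K$ blocks $[t_l,t_{l+1}]$ of length $T_0=T/K$. Let $P_l,\varphi_l,\Sigma_l$ refer
to the $l$-th block, and put $Y_l=Z_{t_{l+1}}$. Let ${\cal H}_l$ be the relative
entropy, for fixed $\xi$, of the law on this block of the backward path of $u$
from $Y_l$ with respect to that of $\hat u$ from the same point. By Girsanov's
theorem, $\sum_l\EB{\cal H}_l\le{\cal H}$. Pinsker's inequality gives
\begin{eqnarray*}
|\varphi_l(k)-\hat\varphi_l(k)|&\le&
\big|(P_l{\rm e}_k-\varphi_l(k){\rm e}_k)(Y_l)\big|\\
&&+\;\big|(\hat P_l{\rm e}_k-\hat\varphi_l(k){\rm e}_k)(Y_l)\big|
+\sqrt{2{\cal H}_l}\,.
\end{eqnarray*}
The first two terms are $\prec|k|T_0^{4/9}$ by Lemmas \ref{conc} and \ref{sample}.
Take expectations and average over $l$. By the Cauchy--Schwarz inequality,
$$\frac1K\sum_l|\varphi_l(k)-\hat\varphi_l(k)|
\,\prec\,|k|T_0^{4/9}+(T^{1/4}/K)^{1/2}\,\prec\,|k|T_0^{4/9}+T_0^{-1/4}.$$
With $k=T_0^{-19/36}e_1$ and (\ref{taylor}), this becomes
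$\sum_l|\Sigma_l-\hat\Sigma_l|\prec KT_0^{35/36}$. Repeated bisection in
(\ref{additive}) gives
$$\Sigma(s,t)-\sum_l\Sigma_l\,\prec\sum_{2^i<K}2^i\,(T/2^i)^{35/36}
\,\prec\,KT_0^{35/36},$$
and the same holds with hats. Since $KT_0^{35/36}\le T^{71/72}$, the claim
(\ref{age}) follows.

{\it Conclusion.} Write $\Sigma(T)=\Sigma(0,T)$. By (\ref{additive}) and
(\ref{age}),
$$|\Sigma(T_1+T_2)-\Sigma(T_1)-\Sigma(T_2)|\,\le\,C(T_1+T_2)^{79/80},
\qquad T_1,T_2\ge1.$$
Hence $\lim_j2^{-j}\Sigma(2^jT)$ exists for every $T>0$, and for $T\ge1$ it is
within $CT^{79/80}$ of $\Sigma(T)$. The limit is additive and non-negative, so it
equals $2\nu T$ for some $\nu\ge0$. Using (\ref{age}) once more,
\begin{equation}\label{variance}
|\Sigma(s,s+T)-2\nu T|\,\le\,CT^{79/80},\qquad s\ge0,\ T\ge1.
\end{equation}

It suffices to prove (ii) for large $T$. Divide $[s,s+T]$ into
$K=\lceil T^{1/36}\rceil$ blocks of length $T_0=T/K$, and put
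$\omega=\nu k_1^2+|k'|^2$. By (\ref{factor}),
$$\Big|\varphi_{s,s+T}(k)-\prod_l\varphi_l(k)\Big|\,\prec\,K|k|T^{4/9}.$$
All factors have modulus at most one. So (\ref{taylor}) and (\ref{variance}) give
$$\Big|\prod_l\varphi_l(k)-e^{-T\omega}\Big|
\,\le\,\sum_l\big|\varphi_l(k)-e^{-T_0\omega}\big|
\,\prec\,K\big(|k|^2T_0^{79/80}+|k|^3T_0^{3/2}+|k|^4T_0^2\big).$$
The four error terms are bounded by constant multiples of
$(|k|\sqrt T)^jT^{-c_j}$, $j=1,\dots,4$, where $c_1=c_4=1/36$, $c_2=35/2880$ and
$c_3=1/72$. Each $c_j$ exceeds $1/100$, which proves (ii).\qed

\noindent{\bf Proof of Proposition \ref{clt}(iii).}
Take $s=0$, $t=T$, $x=0$ and $\theta=T^{-1/2}$. By (\ref{concave}) and
(\ref{mean}),
$$\E\,\frac14\int_0^T\EB(u^\theta-u)^2(r,Z_r)\,\dd r
\,=\,\frac{\theta^2T}4\,=\,\frac14.$$
By Girsanov's theorem and the convexity of relative entropy, the law of
$\zeta_0/\sqrt T$ under $\E\EB$ has relative entropy at most $1/4$ with respect to
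the law of $\zeta^\theta_0/\sqrt T$. By (\ref{shift}), the second law is the first
one translated by $-1$. By (ii), these laws converge to $N(0,2\nu)$ and
$N(-1,2\nu)$. Relative entropy is lower semicontinuous, so $\nu>0$ and
$1/(4\nu)\le1/4$.\qed

\section{Appendix}

This section collects the facts about the equation on finite time intervals which
were used above. They hold in every dimension. A {\it forcing} is a function
$w(t,x)$ which, together with all its spatial derivatives, is continuous and
$O(\sqrt{\log(2+|x|)})$ locally uniformly in $t$. Being a smooth stationary
Gaussian field in $x$, the process $W$ is almost surely a forcing.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] Let $v$ be tame. For data whose spatial derivatives all have polynomial
growth, the equation $\partial_tG=\Delta G-v\,\partial_1G+\Psi$ has a unique
solution of the same kind, given by the Feynman--Kac formula along the backward
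paths of $v$. Solutions of polynomial growth of
$\partial_t\delta=\Delta\delta-\partial_1(v\delta)+\Psi$ obey the comparison
principle, and so are unique.
\item[(ii)] For every forcing $w$ and every tame initial value, (\ref{forced}) has
a unique tame solution. It increases when the initial value is increased, or when
a function non-decreasing in time is added to $w$.
\item[(iii)] Let $v$ be $u$, or $u^f$ for a deterministic $f$, with backward path
$Z^v$ from $(t,x)$. Let $h\in C_c^\infty((0,\infty)\times\R^d)$, let $v_\eps$ be the
same solution for the noise $\xi+\eps h$, and put
$\Psi(r,x)=\int_{-\infty}^{x_1}(\phi*h)(r,z,x')\,\dd z$. Then
$v_\eps-v=\partial_1H_\eps$, where $H_\eps(0)=0$,
$(\partial_t-\Delta)H_\eps=-\frac12(v_\eps^2-v^2)+\eps\Psi$, and
$$\lim_{\eps\to0}\,\eps^{-1}H_\eps(t,x)\,=\int_0^t\EB\Psi(r,Z^v_r)\,\dd r.$$
\item[(iv)] For all $t_0$, $j$ and $a>0$, the variable
$\sup_{t\le t_0}\sup_x(1+|x|)^{-a}|\nabla^ju(t,x)|$ has all moments.
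\end{itemize}
\end{lemma}
{\it Proof.} (i) The drift grows sublinearly, so the backward paths do not explode
and have all moments for fixed $v$. The first claim then follows from It\^o's
formula and interior parabolic estimates \cite{LSU}. For the second, the weight
$\omega=(1+|x|^2)^{-N}$ satisfies $|\Delta\omega|+|v\,\partial_1\omega|\le C\omega$.
If $\Psi\le0$ and $N$ is large, Kato's inequality gives
$\frac{\dd}{\dd t}\int\delta^+\omega\le C\int\delta^+\omega$, and Gronwall's lemma
applies.

(ii) The difference of two solutions solves the second equation of (i), with their
average as drift. This gives uniqueness and monotonicity. For existence, assume
that the initial time is $0$ and $w(0)=0$. Then $y=v-w$ has to solve
$$\partial_ty\,=\,\Delta y-(y+w)\,\partial_1y-y\,\partial_1w+\Delta w-w\,\partial_1w.$$
Fix $t_0$ and $a>0$ with $a(1+t_0)<1/4$, and let $J=(N^2+|x|^2)^{a(1+t)}$. Then
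$\partial_tJ=aJ\log(N^2+|x|^2)$. With $\pm J$ in place of $y$, the right side of
the equation is bounded by $CJ\sqrt{\log(N^2+|x|^2)}$, uniformly in large $N$. So,
for large $N$, the functions $J$ and $-J$ are a supersolution and a subsolution on
$[0,t_0]$ which enclose the initial value.

Now cut off $w$ and the initial value in space. The resulting problems have
bounded classical solutions \cite{LSU}, and these lie between $-J$ and $J$ for one
choice of $N$. Interior estimates, whose constants are polynomial in the local
bounds on the coefficients, allow the cut-off to be removed. The limit is tame
because $a$ is arbitrarily small. By the same compactness and by uniqueness,
solutions converge locally uniformly whenever the data do so and obey common
growth bounds.

(iii) Let $H_\eps$ solve the first equation of (i) with drift $(v+v_\eps)/2$,
source $\eps\Psi$ and initial value zero. Then $\partial_1H_\eps$ and $v_\eps-v$
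solve the same equation, so they are equal. A restart causes no jump in
$v_\eps-v$. The limit follows from the Feynman--Kac formula, because $\Psi$ is
bounded and $v_\eps\to v$. For the same reason, the limit is continuous under
further shifts of the noise.

(iv) Let $u^L$ be the solution for the periodic extension of $\xi$ from a centred
cube of side $L$. In It\^o's formula for the integral of $(u^L)^p$ over a period,
with $p$ even, the non-linear term drops out. Induction on $p$ gives
$\E(u^L(t,x))^p\le C_pt^{p/2}$, uniformly in large $L$. The periodic forcings
agree with $W$ on growing cubes and obey common growth bounds in probability. So
$u^L\to u$ in probability, and Fatou's lemma gives the same moment bound for $u$.

In Duhamel's formula, $u$ is a smooth Gaussian field minus
$\frac12\int_0^t\partial_1e^{(t-r)\Delta}u^2(r)\,\dd r$. This formula gains half a
spatial derivative in every $L^p(\Omega)$ each time it is used. So all spatial
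derivatives of $u$ have all moments and are H\"older continuous in time in
$L^p(\Omega)$. Kolmogorov's criterion bounds their suprema over $[0,t_0]$ times a
unit cube, and summing over cubes gives the claim.\qed

The last lemma is the $L^p$ form of the Gaussian Poincar\'e inequality. The
integrability of the variables to which it was applied follows from
Lemma \ref{basic}(iv) and (\ref{shift}).

\begin{lemma}\label{poincare}
Let $p\ge2$ and let $F\in L^p$ be a function of $\xi$. Suppose that, almost surely,
$F$ is continuously differentiable along every finite-dimensional subspace of
$C_c^\infty((0,\infty)\times\R^d)$, and that its derivative in any such direction
$h$ is at most $\Gamma\|h\|_{L^2}$ in modulus. Then
$\|F-\E F\|_p\le C_p\|\Gamma\|_p$.
\end{lemma}
{\it Proof.} The Maurey--Pisier inequality \cite{P} states that
$\|F-\E F\|_p\le C_p\|\,|\nabla F|\,\|_p$ for a $C^1$ function of finitely many
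independent standard Gaussians, with $C_p$ independent of their number. Expand
$\xi$ in an orthonormal basis of test functions. Apply the inequality to the first
$N$ coordinates, conditionally on the others, and let $N\to\infty$. The
conditional mean converges to $\E F$ by Kolmogorov's zero-one law.\qed

\end{document}
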